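# Non-uniqueness of small entropy solutions of bounded $p$-variation for $2\times2$ hyperbolic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p>3$ we construct a strictly hyperbolic $2\times2$ system of conservation laws in one space dimension, with analytic flux and $r_i\cdot\nabla\lambda_i\ge0$, for which some Hölder continuous data, arbitrarily small in the Wiener class $\mathcal W_p$, have two entropy solutions. Both solutions stay small in $\mathcal W_p$ and satisfy all convex entropy inequalities. One is continuous, and the shocks of the other satisfy the conditions of Lax and Liu. For $p>4$ the system is genuinely nonlinear at every state but one. It follows that the flow of $BV$ solutions has no continuous extension to $\mathcal W_p$.

**Contents.** 1. Introduction. 2. Preliminary material. 3. Main ingredients. 4. Proof of Theorem 1. 5. Justification of Corollary 1 and Remark 1. 6. Appendix.

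## 1 Introduction

For data of small total variation, one-dimensional strictly hyperbolic systems of conservation laws are well posed: admissible solutions exist, are unique and form a Lipschitz semigroup [11, 1, 3]. For two equations, existence is known for much rougher data. Glimm and Lax [12] treated small $L^\infty$ data under genuine nonlinearity (see also [2]). Glass [10] treated data of small $p$-variation, $1\le p\le\frac32$, under a weaker condition on the characteristic fields.

This leaves the question of whether small entropy solutions of infinite variation are determined by their data. We show that in general they are not.

Consider the system
$$u_t+f(u)_x=0,\tag{1.1}$$
where $f$ maps a ball $\Omega\subset\mathbb R^2$ to $\mathbb R^2$, and $Df$ has eigenvalues $\lambda_1<\lambda_2$ with eigenvectors $r_1,r_2$. Following [10], the $i$-th field is called *monotone* if $r_i\cdot\nabla\lambda_i\ge0$ in $\Omega$. It is *genuinely nonlinear* at the states where the inequality is strict. The space $\mathcal W_p$ is normed by
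$$\|v\|_{\mathcal W_p}=\|v\|_\infty+V_p(v),\qquad V_p(v)^p=\sup_{y_0<\dots<y_N}\ \sum_k|v(y_{k+1})-v(y_k)|^p .$$
We use the solution class of [10].

**Definition 1.** An *entropy solution* on $[0,1]$ is a weak solution $u\in L^\infty(0,1;\mathcal W_p)\cap C^{1/p}([0,1];L^p_{loc})$ of (1.1) such that $\eta(u)_t+q(u)_x\le0$ for every convex entropy $\eta$ with flux $q$.

**Theorem 1.** *Let $m\ge1$ be an odd integer. There is an analytic, strictly hyperbolic flux $f$ on a ball $\Omega$ centered at $0$, with monotone fields, such that:*

- *the first field is genuinely nonlinear in $\Omega\setminus\{0\}$;*
- *the second field is genuinely nonlinear in $\Omega$ if $m=1$, and outside one curve transversal to $r_2$ if $m\ge3$.*

*For this flux the following holds. Let $p>3+\frac2{m+1}$ and $\varepsilon>0$. There are a compactly supported $u_0\in C^{1/10}(\mathbb R)$, locally Lipschitz outside $0$, and two entropy solutions $u,v$ on $[0,1]$ with initial value $u_0$, such that:*

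1. *$\|u(t)\|_{\mathcal W_p}+\|v(t)\|_{\mathcal W_p}\le\varepsilon$ for all $t\in[0,1]$;*
2. *$v$ is continuous and conserves every entropy;*
3. *in $\{x\neq0\}$, $u$ is continuous outside a locally finite family of shock curves, which satisfy the conditions of Lax and Liu;*
4. *$u(t)\ne v(t)$ for every $t\in(0,1]$.*

Every $p>3$ is covered by taking $m$ large. For $m=1$, genuine nonlinearity fails at a single state.

Both solutions are limits of classical $BV$ solutions, so neither can be discarded on that ground.

**Corollary 1.** *There are two sequences of entropy solutions $u^k,v^k$ on $[0,\frac12]$, each solution of finite total variation, such that $u^k(0)\to u_0$ and $v^k(0)\to u_0$ in the norm of $\mathcal W_p$, while $u^k(t)\to u(t)$ and $v^k(t)\to v(t)$ in $L^1_{loc}$. Hence the flow of $BV$ solutions has no extension to a ball of $\mathcal W_p$ centered at $0$ that is continuous with values in $L^1_{loc}$.*

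**Remark 1.** The same systems have continuous data, arbitrarily small in $\mathcal W_p$, with uncountably many entropy solutions.

Corollary 1 and Remark 1 are proved in Section 5. We now put the result in context.

**The exponent $3$.** Across a shock of size $a$, the Riemann invariant of the other family jumps by $\mathcal O(a^3)$. The construction needs a sequence of shocks with $\sum a^3=\infty$, so it cannot reach $p\le3$. Uniqueness for $p\le3$, and in particular in the range of [10], is not decided here. Nothing is claimed for systems that are genuinely nonlinear everywhere.

**Previous works.** The lack of a uniqueness theory at this level of regularity is noted in [10]. Bressan, Marconi and Vaidya [4] single out the extension of the semigroup to $L^\infty$ data as a major open problem. For genuinely nonlinear $2\times2$ systems, they prove uniqueness when the variation decays faster than $1/t$. For the same systems, Cheng, Faile and Krupa [8] prove uniqueness in the Glimm–Lax class for small data with any positive Sobolev regularity. Small $BV$ solutions are also unique in a large class of bounded solutions [6]. The exponent $3$ appears in the existence theorem of Haspot and Junca [13] for systems with a linearly degenerate field.

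On the negative side, ill-posedness and growth phenomena at infinite variation are known for three equations [5, 16]. For two equations, Chen, Vasseur and Yu [7] obtain non-unique continuous weak solutions by convex integration; according to [8], it is not known whether these satisfy an entropy inequality. Krupa [14] applies convex integration under a single entropy inequality. The solutions below are built by the method of characteristics and satisfy all the entropy inequalities.

**Ideas of proof.** Let $(s,w)$ be Riemann coordinates. The first speed is close to $0$, and its derivative in $s$ is comparable to $w^2+s^{10}$. The second speed is $1/(1+w^m)$.

The datum has $w=0$, and $s$ oscillates near $x=0^+$ with amplitude $x$ and wavelength $x^{4+\alpha}$, for a suitable $\alpha>0$. As long as $w=0$, the nonlinearity is too weak to break these oscillations. This gives the continuous solution $v$.

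Suppose instead that a 2-wave with $w>0$ runs through the oscillations. It makes them break. Each resulting 1-shock, of amplitude $a$, raises $w$ by about $\frac23a^3w^2$. Since $\sum a^3$ diverges at the origin, this feedback lets the 2-wave emerge from the origin with zero initial strength. The picture resembles a detonation, as in Majda's model [15], with the oscillations as fuel. Amplification by repeated crossings also drives Young's $3\times3$ example [16].

Two choices make this construction exact. The flux is designed so that the 1-shocks inside the 2-wave are stationary, which makes $w$ explicit. The datum is chosen last: we prescribe a simple pattern behind the 2-wave and follow the 1-characteristics back to $t=0$.

**Structure of the paper.** Section 2 defines the system and describes its shocks. Section 3 constructs the amplified 2-wave. Section 4 proves Theorem 1, and Section 5 its consequences. The computations behind Section 2 are in the Appendix.

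**General notation.** The constants $c,C>0$, and those in $\mathcal O(\cdot)$, depend only on $m$, $p$ and the exponent $\alpha$ of Section 3. In Sections 3 and 4, $o(1)$ denotes a quantity that tends to $0$ with $x$, uniformly in the other variables. Superscripts $-$ and $+$ denote left and right traces.

## 2 Preliminary material

### 2.1 The system

Fix an odd $m\ge1$. For $(s,w)$ near $0$, let $\phi(s,w)$ be the analytic solution of
$$\partial_s\phi=s\,\psi,\qquad \psi:=\frac{\phi^2s+12s^{11}}{1-\phi s^3},\qquad \phi(0,w)=w.\tag{2.1}$$
Set
$$F(s,w)=\Big(\tfrac12\phi^2s^2+s^{12},\ \phi\Big),\qquad U(s,w)=\Big(s,\tfrac12s^2\Big)+\int_0^w(1+y^m)\,\partial_wF(s,y)\,dy.\tag{2.2}$$
Then $U(0)=F(0)=0$ and $DU(0)$ is the identity. The flux of Theorem 1 is
$$f=F\circ U^{-1}$$
on a small ball $\Omega$. We identify a state $U(s,w)$ with the pair $(s,w)$. We also set
$$\rho=1+\int_0^w(1+y^m)\,\partial_w\psi(s,y)\,dy,\qquad\lambda=\frac\psi\rho,\qquad\mu=\frac1{1+w^m},\qquad h=w^2+s^{10}.$$

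**Proposition 2.1.** *Near the origin,*
$$\partial_sF=\psi\,(1,s),\qquad\partial_sU=\rho\,(1,s),\qquad\partial_wF=\mu\,\partial_wU,\qquad\partial_w\psi=\mu\,\partial_w\rho.\tag{2.3}$$
*The functions $\psi$ and $\lambda$ have the sign of $s$, and*
$$|\psi|+|\lambda|\le C|s|h,\qquad ch\le\partial_s\psi\le Ch,\qquad ch\le\partial_s\lambda\le Ch.\tag{2.4}$$

By (2.3), we may take $\lambda_1=\lambda$, $r_1=\partial_sU$, $\lambda_2=\mu$ and $r_2=-\partial_wU$. Then
$$r_1\cdot\nabla\lambda_1=\partial_s\lambda\ge ch,\qquad r_2\cdot\nabla\lambda_2=mw^{m-1}\mu^2 .$$
These are the properties of the fields stated in Theorem 1. For locally Lipschitz functions, (1.1) is equivalent to
$$s_t+\lambda(s,w)s_x=0,\qquad w_t+\mu(w)w_x=0,\tag{2.5}$$
and such solutions conserve every entropy.

### 2.2 Shock waves

All states below are close to $0$. We use the classical fact that the Hugoniot locus of a state consists of two smooth curves, one for each family [9, Chapter VIII].

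**Proposition 2.2.** *A 1-shock with $s^->s^+$, and a 2-shock with $w^-<w^+$, satisfy the conditions of Lax and Liu and all convex entropy inequalities.*

Admissibility for monotone fields is proved in [10, Proposition 2.5]. A short proof is included in the Appendix.

Three kinds of shocks will occur.

**Proposition 2.3.**

1. *(Stationary 1-shocks.) For small $a>0$, define $\Phi_a$ by $\phi(-a,\Phi_a(w))=\phi(a,w)$. The left state $(a,w)$ and the right state $(-a,\Phi_a(w))$ are joined by a 1-shock of speed $0$. Moreover $\Phi_a'=1+\mathcal O(a)$, and*
$$\frac1w-\frac1{\Phi_a(w)}=\frac23a^3\big(1+\mathcal O(a^3)\big)\qquad\text{for } w\ge a^2.\tag{2.6}$$

2. *(2-shocks.) There are smooth functions $E$ and $\tau$ of $(\sigma,b,W)$, with $E=1$ for $W=b$, such that the left state $(\sigma,b)$ and the right state $(\sigma E,W)$ are joined by a 2-shock of speed $1/(1+\tau)$. As $\sigma\to0$, $W\to0^+$ and $b/W\to0$,*
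$$\tau=(1+o(1))\frac{W^m}{m+1}.\tag{2.7}$$

3. *(1-shocks near $w=0$.) There is a smooth function $H(\sigma^-,\sigma^+,b)$ such that the left state $(\sigma^-,b)$ and the right state $(\sigma^+,H)$ are joined by a 1-shock. If $|\sigma^\pm|\le2a$ and $|b|\le a^6$, its speed is $\mathcal O(a^{11})$, and $|H-b|\le Ca^{13}$.*

Propositions 2.1–2.3 are proved in the Appendix.

## 3 Main ingredients

### 3.1 Scales

Given $p>3+\frac2{m+1}$, fix $\alpha$ with
$$\frac2{m+1}<\alpha<\min\Big(p-3,\ \frac5{m+3}\Big),$$
and put $\kappa=3+\alpha$. Then $\alpha<\frac54$, and
$$\kappa<p,\qquad 1+(m+2)\alpha>\kappa,\qquad\kappa+1+(m+2)\alpha<9.\tag{3.1}$$
Let $n$ be a large integer; all statements below hold for $n$ large enough. For $j\ge n$, define
$$x_j=j^{-1/\kappa},\qquad I_j=(x_{j+1},x_j),\qquad\ell_j=|I_j|.$$
We call $I_j$ a *cell*. Its length $\ell_j$ is comparable to $x_j^{\kappa+1}$. The size of the 2-wave at $x$ will be comparable to
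$$g(x)=\frac{3\alpha}{2\kappa}\,x^\alpha .$$
Comparing sums with integrals gives
$$\sum_{y<x_j<x}\frac23x_j^3=\frac1{g(y)}-\frac1{g(x)}+\mathcal O(x^3),\qquad\sum_{i\ge j}x_i^\gamma\le C_\gamma\, x_j^{\gamma-\kappa}\quad(\gamma>\kappa).\tag{3.2}$$

### 3.2 The amplified fan

A 2-characteristic carrying the value $w$ is a straight line with $d(t-x)/dx=w^m$. We construct a fan of such characteristics issued from the origin. On the line $x=x_j$, those with $w\ge w_j^*:=\frac12g(x_j)$ will meet a stationary shock of amplitude $x_j$.

Put $\Phi_j=\Phi_{x_j}$. The value to the left of $x_j$ is recovered from the value $\omega$ to the right by
$$\Psi_j(\omega)=\begin{cases}\omega,&0\le\omega\le w_j^*,\\ w_j^*,&w_j^*\le\omega\le\Phi_j(w_j^*),\\ \Phi_j^{-1}(\omega),&\omega\ge\Phi_j(w_j^*).\end{cases}$$
This map is continuous and nondecreasing, and $\Psi_j(\omega)\le\omega$ by (2.6). The middle case corresponds to a centered 2-rarefaction, emitted at the point where the shock is born.

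For $x$ in a cell, small $\omega\ge0$ and $0<y<x$, let $R(y;x,\omega)$ be obtained from $\omega$ by applying $\Psi_j$ at each $x_j\in(y,x)$, from right to left. Set
$$\vartheta(x,\omega)=\int_0^xR(y;x,\omega)^m\,dy .$$
For $x\in I_j$,
$$\vartheta(x,\omega)=\vartheta\big(x_{j+1}^-,\Psi_{j+1}(\omega)\big)+(x-x_{j+1})\,\omega^m.\tag{3.3}$$
Thus $\vartheta$ is continuous and strictly increasing in $\omega$, and $\vartheta(x,0)=0$.

**Lemma 3.1.** *For fixed $\Lambda\ge\frac34$,*
$$\vartheta(x,\Lambda g(x))=\big(J(\Lambda)+o(1)\big)\,x\,g(x)^m,\qquad J(\Lambda)=\int_0^1\Big(z^{-\alpha}-1+\frac1\Lambda\Big)^{-m}dz .$$

*Proof.* Write $R(y)=R(y;x,\Lambda g(x))$. As long as the third case in the definition of $\Psi_j$ applies, (2.6) and (3.2) give
$$\frac1{R(y)}=\big(1+\mathcal O(x^3)\big)\Big(\frac1{g(y)}-\frac1{g(x)}+\frac1{\Lambda g(x)}\Big).$$
The last factor is at most $4/(3g(y))$, so $R(y)\ge(\frac34+o(1))g(y)$. On the other hand $\Phi_j(w_j^*)=(\frac12+o(1))g(x_j)$. By induction, the third case always applies and the formula holds on $(0,x)$. We conclude by integrating, with $y=zx$. ∎

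The function $J$ is strictly increasing, $J(1)=1/(1+m\alpha)$, and $\Lambda^{-m}J(\Lambda)\to0$ as $\Lambda\to\infty$ by dominated convergence. Fix $\Lambda_0>1$ such that
$$(1+m\alpha)J(\Lambda_0)<\frac{\Lambda_0^m}{m+1}.\tag{3.4}$$
Set
$$\Theta_-(x)=J(1)\,x\,g(x)^m,\qquad\Theta_+(x)=J(\Lambda_0)\,x\,g(x)^m .$$
On the region $\mathcal R=\{0<x\le x_n,\ 0\le t\le x+\Theta_+(x)\}$, define $w(t,x)$ by
$$w=0\ \text{ if } t\le x,\qquad t=x+\vartheta(x,w)\ \text{ if } t\ge x .$$
For $j>n$ put $t_j^*=x_j+\vartheta(x_j^-,w_j^*)$. We call $S_j=\{x=x_j,\ t\ge t_j^*\}$ a *slit*.

**Proposition 3.2.**

1. *The function $w$ is nondecreasing in $t$, and $0\le w\le2\Lambda_0g(x)$. It equals $(1+o(1))g(x)$ on the curve $t=x+\Theta_-(x)$, and $(\Lambda_0+o(1))g(x)$ on the curve $t=x+\Theta_+(x)$. In particular $t_j^*<x_j+\Theta_-(x_j)$.*
2. *Outside the slits, $w$ is continuous. Outside the slits and the line $t=x$, it is locally Lipschitz and solves $w_t+\mu(w)w_x=0$. On $S_j$, for $t>t_j^*$, one has $w^+=\Phi_j(w^-)$.*
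3. *If $x\in I_j$ and $\Theta_-\le t-x\le\Theta_+$, then $|w_t|\le Cg(x)^{1-m}/\ell_j$.*
4. *One has $\int_0^{t_j^*}w(t,x_j)^2\,dt\ge c\,\ell_j\,g(x_j)^{m+2}$.*

*Proof.* Item 1 follows from Lemma 3.1 and the monotonicity of $\vartheta$ and $J$.

By (3.3), $w$ is constant along lines of slope $dt/dx=1+w^m$ in each cell. It is locally Lipschitz where it is positive, because of the last term of (3.3).

On $x=x_j$ we have $\vartheta(x_j^+,\omega)=\vartheta(x_j^-,\Psi_j(\omega))$. Hence $w^+=w^-$ for $t<t_j^*$, and $w^+=\Phi_j(w^-)$ for $t>t_j^*$. Near a point $(t,x_j)$ with $x_j<t<t_j^*$, the map $\Psi_j$ is the identity, and the contribution of $I_j$ to $\vartheta$ gives the Lipschitz bound. This proves item 2.

In the region of item 3 we have $w\ge\frac34g(x)$. There $\Psi_{j+1}=\Phi_{j+1}^{-1}$ has derivative $1+o(1)$. The contribution $\ell_{j+1}\Psi_{j+1}(\omega)^m$ of the cell $I_{j+1}$ to $\vartheta$ therefore increases at a rate at least $c\,\ell_jg^{m-1}$. All other contributions are nondecreasing, and item 3 follows.

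Finally, on $x=x_j$ one has $\frac12w_j^*\le w\le w_j^*$ during a time
$$\vartheta(x_j^-,w_j^*)-\vartheta(x_j^-,\tfrac12w_j^*)\ge c\,\ell_j\,g(x_j)^m,$$
by (3.3). This gives item 4. ∎

### 3.3 Characteristics of the first family

Let $s$ be a small constant. By the last identity in (2.3) and the equation for $w$,
$$\partial_t\big[\rho(s,w)\big]+\partial_x\big[\psi(s,w)\big]=0$$
in $\mathcal R$ outside the slits. The line $t=x$ contributes nothing, since $w$ is continuous there. As $\rho(s,0)=1$, the function
$$Y(t,x;s)=x-\int_0^t\psi\big(s,w(t',x)\big)\,dt'$$
is $C^1$ outside the slits, with $Y_x=\rho$ and $Y_t=-\psi$. It extends continuously to each side of each slit.

The level curves of $Y(\cdot,\cdot;s)$ are graphs $x=\gamma(t)$ with $\dot\gamma=\lambda(s,w)$. We call them *1-characteristics of value $s$*.

**Lemma 3.3.** *Along a 1-characteristic of value $s$,*
$$\frac d{dt}\,\partial_sY=-\rho\,\partial_s\lambda.\tag{3.5}$$
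*If it meets $\overline{I_j}$ and $|s|\le Cx_j$, then $\int h\,dt=o(x_j^\kappa)$ along it, and its total horizontal displacement is $o(\ell_j)$.*

*Proof.* The left side of (3.5) equals $\lambda\,\partial_s\rho-\partial_s\psi$, and $\psi=\lambda\rho$.

The curve is almost vertical, so it spends a time at most $Cx_jg(x_j)^m$ in the set $\{w>0\}$. By (3.1),
$$\int h\,dt\le Cx_j^{1+(m+2)\alpha}+Cx_j^{10}=o(x_j^\kappa).$$
The displacement is at most $Cx_j\int h\,dt$ by (2.4). ∎

## 4 Proof of Theorem 1

### 4.1 Structure of the proof

We construct the solutions for $0\le t\le x_n/2$ and rescale at the end. From left to right, the solution $u$ consists of:

- the state $0$, for $x\le0$;
- a *wake* of non-interacting 1-waves;
- a 2-shock along a curve $t=T(x)$;
- the fan of Section 3.2, crossed by 1-waves and by stationary shocks on the slits;
- a simple 1-wave with $w=0$, for $x\ge t$.

We first construct the 2-shock, then the wake, and then $s$ ahead of the 2-shock. The last step produces the initial datum.

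### 4.2 The 2-shock

In the wake, $w$ will have a constant value $b_j$ between two consecutive 1-shocks, and $s$ will increase from $\sigma_j^l$ to $\sigma_j^r$. Let $\mathcal K$ be the set of sequences $(b_j,\sigma_j^l,\sigma_j^r)_{j\ge n}$ with
$$|b_j|\le x_j^6,\qquad \tfrac12x_{j+1}\le-\sigma_j^l\le2x_{j+1},\qquad \tfrac12x_j\le\sigma_j^r\le2x_j .$$
It is convex, and compact for the product topology.

Given an element of $\mathcal K$, set $b(x)=b_j$ on $I_j$. Let $\sigma(x)$ be equal to $\sigma_j^l$ on the left third of $I_j$, equal to $\sigma_j^r$ on the right third, and affine in between.

We look for a 2-shock $t=T(x)=x+\Theta(x)$ with left state $(\sigma(x),b(x))$. By Proposition 2.3(2), it must satisfy
$$\Theta'(x)=\tau\big(\sigma(x),b(x),W(x)\big),\qquad W(x):=w\big(x+\Theta(x),x\big).\tag{4.1}$$
We solve this equation for decreasing $x$, starting from $\Theta(x_n)=\Theta_-(x_n)$.

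**Lemma 4.1.** *This problem has a unique continuous solution on $(0,x_n]$, and $\Theta_-\le\Theta\le\Theta_+$. On $I_j$ one has $|W'|\le Cg/\ell_j$. The traces of $W$ at each $x_j$ depend continuously on the element of $\mathcal K$.*

*Proof.* By Proposition 3.2(3), the right side of (4.1) is Lipschitz in $\Theta$ on each cell, between the two bounds. Since $|b|\le Cx^6=o(g)$, formula (2.7) applies. Where $\Theta=\Theta_-$, it gives
$$\tau=(1+o(1))\frac{g^m}{m+1}<g^m=\Theta_-' .$$
Where $\Theta=\Theta_+$, it gives, by (3.4),
$$\tau=(1+o(1))\frac{\Lambda_0^mg^m}{m+1}>(1+m\alpha)J(\Lambda_0)g^m=\Theta_+' .$$
So the solution cannot leave the strip as $x$ decreases, and it extends to $(0,x_n]$.

The equation for $w$ gives $W'=(\tau-W^m)w_t$, whence the bound on $W'$. On $[x_j,x_n]$ only finitely many parameters are involved, and continuity follows from the standard theory of differential equations. ∎

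The value of $s$ on the right side of the 2-shock is
$$\hat s(x)=\sigma(x)\,E\big(\sigma(x),b(x),W(x)\big).$$
By Lemma 4.1,
$$|\hat s|\le Cx_j,\qquad|\hat s'|\le Cx_j/\ell_j\le Cx_j^{-\kappa}\qquad\text{on }I_j.\tag{4.2}$$

The next lemma matches the 2-shock with the stationary shocks ahead of it and the 1-shocks behind it.

**Lemma 4.2.** *There is an element of $\mathcal K$ such that, for all $j\ge n$,*
$$\hat s(x_j^-)=x_j,\qquad\hat s(x_{j+1}^+)=-x_{j+1},\qquad b_j=H(\sigma_{j+1}^r,\sigma_j^l,b_{j+1}).\tag{4.3}$$

*Proof.* Map each element of $\mathcal K$ to the sequence
$$\tilde\sigma_j^r=\frac{x_j}{E(\sigma_j^r,b_j,W(x_j^-))},\qquad\tilde\sigma_j^l=\frac{-x_{j+1}}{E(\sigma_j^l,b_j,W(x_{j+1}^+))},$$
$$\tilde b_j=\sum_{i>j}\big(H(\sigma_i^r,\sigma_{i-1}^l,b_i)-b_i\big).$$
We have $E=1+o(1)$. By Proposition 2.3(3) and (3.2), the series converges uniformly on $\mathcal K$, and $|\tilde b_j|\le Cx_j^{13-\kappa}\le x_j^6$.

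So the map sends $\mathcal K$ into itself, and it is continuous by Lemma 4.1. The Schauder–Tychonoff theorem gives a fixed point. Any fixed point satisfies (4.3). ∎

We fix this element of $\mathcal K$ from now on.

### 4.3 The wake

We define $u$ for $T(x)<t\le1$. For $j>n$, the last relation in (4.3) says that $(\sigma_j^r,b_j)$ and $(\sigma_{j-1}^l,b_{j-1})$ are joined by a 1-shock. Draw this shock as a straight line issued from $(T(x_j),x_j)$. Its speed is $\mathcal O(x_j^{11})$.

Between the two shocks issued from the ends of $I_j$, set $w=b_j$. For $\xi$ in the middle third of $I_j$, set $s=\sigma(\xi)$ on the line
$$x=\xi+(t-T(\xi))\,\lambda(\sigma(\xi),b_j).$$
The speed of this line is $\mathcal O(x_j^{11})$, and the derivative of this speed in $\xi$ is $\mathcal O(x_j^{10-\kappa})$. Hence $\partial x/\partial\xi=1+o(1)$, and the lines do not cross.

Since $x_j^{11}=o(\ell_j)$, the lines do not reach the two shocks either. In the two remaining strips we set $s=\sigma_j^l$ and $s=\sigma_j^r$.

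This defines a Lipschitz solution of (2.5) between consecutive shocks. Its trace on the curve $t=T(x)$ is $(\sigma,b)$.

### 4.4 Ahead of the 2-shock

Let $\mathcal P=\{0<x\le x_n,\ 0\le t\le T(x)\}\subset\mathcal R$. In $\mathcal P$ we take for $w$ the fan of Section 3.2.

We need a solution of $s_t+\lambda s_x=0$ with trace $\hat s$ on $t=T(x)$, and with traces $s^-=x_j$, $s^+=-x_j$ on $S_j$. Note that $T'=1+o(1)$, while 1-characteristics are almost vertical. A 1-characteristic followed backward from a point of $\mathcal P$ therefore stays in $\mathcal P$.

**1. Characteristics ending on the 2-shock.** For $\xi\in\overline{I_j}$, follow backward the 1-characteristic $\gamma_\xi$ of value $\hat s(\xi)$ from $(T(\xi),\xi)$. At the ends of the cell, we use the traces from inside the cell.

This curve stays in $I_j$ for $t<T(\xi)$. Indeed, by Lemma 3.3 it could only reach an endpoint at distance $o(\ell_j)$ from $\xi$. By (4.2) and (4.3), $\hat s(\xi)$ is positive near the right endpoint and negative near the left one. Since $\lambda$ has the sign of $s$, the curve moves away from that endpoint as $t$ decreases.

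The curve is defined by
$$Y\big(t,\gamma_\xi(t);\hat s(\xi)\big)=Y\big(T(\xi),\xi;\hat s(\xi)\big).$$
Differentiating in $\xi$ and using (3.5), we get
$$\rho\,\partial_\xi\gamma_\xi(t)=(\rho-\psi T')\big|_{(T(\xi),\xi)}-\hat s'(\xi)\int_t^{T(\xi)}\rho\,\partial_s\lambda\,dt'=1+o(1).$$
The last equality follows from (4.2), (2.4) and Lemma 3.3.

So the curves $\gamma_\xi$ foliate the part of $\mathcal P$ between the two extreme ones. Setting $s=\hat s(\xi)$ on $\gamma_\xi$ gives a solution there, with $|s_x|\le Cx_j^{-\kappa}$.

**2. Characteristics focusing at the tip of a slit.** For $j>n$ and $|s|\le x_j$, follow backward the 1-characteristic $\chi_s$ of value $s$ from $(t_j^*,x_j)$. By Lemma 3.3 it stays within $o(\ell_j)$ of $x_j$, so it meets no slit. Differentiating its equation in $s$ gives
$$\rho\,\partial_s\chi_s(t)=-\int_t^{t_j^*}\rho\,\partial_s\lambda\,dt'<0\qquad\text{for }t<t_j^* .$$
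These curves therefore carry a locally Lipschitz solution. It is a compression wave, decreasing from $x_j$ to $-x_j$, which focuses at $(t_j^*,x_j)$.

At $t=0$ we have
$$\chi_s(0)=x_j-\int_0^{t_j^*}\psi\big(s,w(t,x_j)\big)\,dt .$$
By (2.4), Proposition 3.2(4) and (3.1),
$$|\partial_s\chi_s(0)|\ge c\,\ell_j\,g(x_j)^{m+2}\ge c\,x_j^9.\tag{4.4}$$

**3. The remaining regions.** To the left of $S_j$, consider the extreme curve $\gamma_{x_j}$ of step 1 and the extreme curve $\chi_{x_j}$ of step 2. By (4.3), both are level curves of $Y(\cdot,\cdot;x_j)$.

Along the left side of the slit, $Y_t=-\psi<0$. Hence $\gamma_{x_j}$ has the lower level, and it lies strictly to the left of $\chi_{x_j}$. In the region bounded by these two curves and the slit, we set $s=x_j$. In the same way we set $s=-x_j$ in the corresponding region to the right of the slit.

**4. The initial datum.** Choose a zero $x_*$ of $\hat s$ in $I_n$. The characteristic $\gamma_{x_*}$ is vertical and carries $s=0$. Steps 1–3 define $s$ in $\mathcal P\cap\{x\le x_*\}$, and $s$ is locally Lipschitz outside the slits.

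We now restrict to $t\le x_n/2$. For these times, $w=0$ near $x=x_*$. We extend $u$ by $0$ for $x\ge x_*$ and for $x\le0$.

Let $s_0=s(0,\cdot)$ and $u_0=U(s_0,0)$. By step 1 and (4.4),
$$|s_0(x)|\le Cx,\qquad|s_0'(x)|\le Cx^{-9}\qquad\text{for }x>0.\tag{4.5}$$
Thus $u_0$ is compactly supported and locally Lipschitz outside $0$. It belongs to $C^{1/10}(\mathbb R)$, because $\min(x,x^{-9}d)\le d^{1/10}$ for all $x,d>0$.

### 4.5 End of the proof

**The continuous solution.** By (2.4) and (4.5),
$$\Big|\frac d{dy}\lambda(s_0(y),0)\Big|\le Cy^{10}y^{-9}\le\frac12\qquad\text{on the support of } s_0 .$$
The formula
$$v\big(t,\ y+t\lambda(s_0(y),0)\big)=u_0(y)$$
therefore defines a continuous function for $t\le1$. It solves (2.5) in $\{x\ne0\}$, with $w=0$.

The function $u$ also has $w=0$ for $x\ge t$, and it coincides with $v$ there. But for every $t>0$, $u(t)$ has $w>0$ on an interval. So $u(t)\ne v(t)$.

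**Entropy inequalities.** In $\{x\ne0\}$, $u$ is a locally Lipschitz solution of (2.5) outside a locally finite family of Lipschitz curves. These curves are of four kinds.

- The line $t=x$. Here $u$ is continuous.
- The slits. Here the states are $(x_j,w^-)$ and $(-x_j,\Phi_j(w^-))$, so the jump is a stationary 1-shock by Proposition 2.3(1).
- The curve $t=T(x)$. Here the jump is a 2-shock by (4.1) and the definition of $\hat s$, and $b<W$.
- The 1-shocks of the wake. Here $\sigma_j^r>0>\sigma_{j-1}^l$.

All these shocks are admissible by Proposition 2.2. Their endpoints and intersection points are isolated, and contribute nothing to the weak formulation because $u$ is bounded. So (1.1) and all convex entropy inequalities hold in $\{x\neq0\}$.

Moreover $u(t,x)\to0$ as $x\to0$, uniformly in $t$. Multiply the test function by a cutoff that vanishes for $|x|\le\delta$ and equals $1$ for $|x|\ge2\delta$. The resulting error tends to $0$ with $\delta$, so the equation and the inequalities hold across $x=0$. The same argument shows that $v$ is a weak solution and conserves every entropy.

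**Estimates in $\mathcal W_p$.** Consider $u$ at a fixed time.

On $\overline{I_j}$, the function $s$ runs through a bounded number of the profiles constructed above: $\sigma$, $\hat s$, compression waves and constants. Hence
$$\sup_{\overline{I_j}}|s|+TV(s;\overline{I_j})\le Cx_j.\tag{4.6}$$
Take any partition of $\mathbb R$. The increments with both endpoints in $\overline{I_j}$ contribute at most $Cx_j^p$ to the sum of $p$-th powers. At most one other increment has its right endpoint in $(x_{j+1},x_j]$, and it contributes at most $Cx_j^p$. At most one increment ends to the right of $x_n$ and is nonzero. By (3.2),
$$V_p(s)^p\le C\sum_{j\ge n}x_j^p\le Cx_n^{p-\kappa}.$$

The function $w$ has compact support, and it is nonincreasing in $x$ between shocks. Its jumps are:

- $\mathcal O(x_j^{3+2\alpha})$ on $S_j$, by (2.6);
- $\mathcal O(x_n^\alpha)$ on the 2-shock;
- $\mathcal O(x_j^{13})$ on the $j$-th shock of the wake.

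By (3.2), $TV(w)\le Cx_n^\alpha$. Since $U$ is Lipschitz,
$$\|u(t)\|_{\mathcal W_p}\le C\big(x_n^{1-\kappa/p}+x_n^\alpha\big).\tag{4.7}$$

**Time estimates.** All characteristics and shocks have bounded speed. Hence $|D_ts|\le C|D_xs|$ and $|D_tw|\le C|D_xw|$ as measures in $\{x>0\}$. With (4.6), this gives
$$\int_{I_j}|s(t)-s(t')|^p\,dx\le Cx_j^p\,|t-t'| .$$
Summing over $j$ and using the bound on $TV(w)$, we obtain
$$\int_{\mathbb R}|u(t)-u(t')|^p\,dx\le C\big(x_n^{p-\kappa}+x_n^\alpha\big)|t-t'|.\tag{4.8}$$
The solution $v$ satisfies (4.6) with $w=0$, so it satisfies (4.7) and (4.8) as well.

**Conclusion.** Choose $n$ so large that the right side of (4.7) is at most $\varepsilon/2$. Then dilate $t$ and $x$ by the factor $2/x_n$. This preserves the equation, the entropy conditions and the estimates (4.7)–(4.8), and the time interval becomes $[0,1]$. Theorem 1 is proved. ∎

## 5 Justification of Corollary 1 and Remark 1

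### 5.1 Approximation by $BV$ solutions

We work before the final dilation, for $0\le t\le x_n/4$, and take $k$ large.

Let $z_k$ be a zero of $s_0$ in $I_k$. The solution $v$ vanishes on the line $x=z_k$. Hence $v^k=v\,\mathbf 1_{\{x\ge z_k\}}$ is a Lipschitz solution, and $v^k\to v$ uniformly.

Next consider the wake shock issued from $(T(x_k),x_k)$. For $t\ge T(x_k)$, replace $u$, to the left of this shock, by the constant left state of the shock. The result is again an entropy solution. Shift it in time by $T(x_k)$ and call it $u^k$.

Only finitely many cells remain, so $u^k$ has finite total variation. By (4.8), $u^k(t)\to u(t)$ in $L^1_{loc}$.

For $x\ge T(x_k)$ we have $u^k(0,x)=v(T(x_k),x)$. For $x\le T(x_k)$, both $u^k(0,x)$ and $u_0(x)$ tend to $0$ uniformly as $k\to\infty$. Therefore $u^k(0)\to u_0$ uniformly.

The estimate (4.7) holds with any exponent $p'\in(\kappa,p)$ in place of $p$. So both sequences of data are bounded in $\mathcal W_{p'}$. The inequality
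$$V_p(z)^p\le\big(2\|z\|_\infty\big)^{p-p'}V_{p'}(z)^{p'}$$
then gives their convergence in $\mathcal W_p$. This proves Corollary 1. ∎

### 5.2 Uncountably many solutions

After the dilation, $u(t)$ and $v(t)$ are supported in $[0,2]$ for all $t\le1$. Perform the construction for integers $n_1,n_2,\dots$ increasing so fast that the right sides of (4.7) and (4.8) have an arbitrarily small sum. Translate the $k$-th pair of solutions by $3k$.

The supports are then disjoint. For each $k$ we may choose either solution of the $k$-th pair. Every choice gives an entropy solution, and all these solutions have the same continuous initial value. ∎

## 6 Appendix

### 6.1 Proof of Proposition 2.1

By (2.1),
$$\partial_sF_1=\phi^2s+12s^{11}+\phi s^3\psi=\psi,\qquad\partial_sF_2=s\psi .$$
Differentiating (2.2) and the definition of $\rho$ gives the rest of (2.3).

From (2.1) we have $|\partial_s\phi|\le Cs^2(\phi^2+s^{10})$. By Gronwall's lemma, $\phi=w+\mathcal O(|s|^3h)$ and $\partial_s\phi=\mathcal O(s^2h)$. Substituting in the formula for $\psi$ and in its derivative, we get
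$$\psi=w^2s+12s^{11}+\mathcal O(s^4h),\qquad\partial_s\psi=w^2+132s^{10}+\mathcal O(|s|^3h).$$
Since $\rho$ is smooth and close to $1$, we also have $\partial_s\lambda=\partial_s\psi/\rho+\mathcal O(|s|h)$. This proves (2.4) and the statement on signs.

Integrating $\partial_s\phi=s\psi$ once more gives
$$\phi=w+\tfrac13w^2s^3+\mathcal O\big(w^2s^6+|s|^{13}\big),\tag{6.1}$$
which is used below. ∎

### 6.2 Proof of Proposition 2.2

Let $\epsilon\mapsto u(\epsilon)$ be the $i$-th Hugoniot curve through $u^-$, with $\dot u(0)=r_i(u^-)$ and speed $\Sigma(\epsilon)$. The shocks in the statement are those with $\epsilon<0$. Differentiating the Rankine–Hugoniot relation gives
$$(Df(u)-\Sigma)\,\dot u=\dot\Sigma\,(u-u^-).\tag{6.2}$$
Put $d=\lambda_i(u)-\Sigma$, and decompose (6.2) in the eigenbasis at $u$. The $i$-th component gives $d=k\,\epsilon\,\dot\Sigma$, with $k$ close to $1$. The other one shows that the component of $\dot u$ along $r_{3-i}$ is $\mathcal O(|d|)$. Since the field is monotone,
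$$\dot d\ge-C|d|-\dot\Sigma .$$

Suppose that $d>0$ on an interval $(\epsilon_1,\epsilon_2)$, with $\epsilon_2\le0$ and $d(\epsilon_2)=0$. On this interval $\dot\Sigma<0$, so $\dot d\ge-Cd$. This contradicts $d(\epsilon_2)=0$. As $d(0)=0$, we conclude that $d\le0$ and $\dot\Sigma\ge0$ for $\epsilon<0$.

This is Liu's condition, and it gives Lax's inequalities $\lambda_i(u)\le\Sigma\le\lambda_i(u^-)$.

Finally, let $\eta$ be a convex entropy with flux $q$. By (6.2), for $\epsilon<0$,
$$\frac d{d\epsilon}\big([q]-\Sigma[\eta]\big)=\dot\Sigma\,\big(\eta(u^-)-\eta(u)-\nabla\eta(u)\cdot(u^--u)\big)\ge0 .$$
Hence $[q]-\Sigma[\eta]\le0$ for $\epsilon<0$, which is the entropy inequality. ∎

### 6.3 Proof of Proposition 2.3

**1.** By (2.2), $F$ depends only on $\phi$ and $s^2$. So $F$ takes the same value at $(a,w)$ and at $(-a,\Phi_a(w))$. The jump has speed $0$, and therefore belongs to the first family.

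Since $\partial_w\phi=1+\mathcal O(s)$, we have $\Phi_a'=1+\mathcal O(a)$. By (6.1),
$$\Phi_a(w)-w=\tfrac13a^3\big(w^2+\Phi_a(w)^2\big)\big(1+\mathcal O(a^3)\big)+\mathcal O(a^{13}).$$
For $w\ge a^2$, the right side equals $\frac23a^3w^2(1+\mathcal O(a^3))$. This gives (2.6).

**2.** Parametrize the second Hugoniot curve through $(\sigma,b)$ by $W$, and write its points as $(S,W)$. On $s=0$ we have $U_1=F_1=0$, so this line is a Hugoniot curve. Thus $S=0$ when $\sigma=0$. Also $S=\sigma$ when $W=b$. Hence $S=\sigma E$ with $E$ as stated.

The Rankine–Hugoniot relation is $[U]=(1+\tau)[F]$. Integrating first in $w$ and then in $s$, and using (2.3), it reads
$$\int_b^W(y^m-\tau)\,\partial_wF(\sigma,y)\,dy+\int_\sigma^S\big(\rho-(1+\tau)\psi\big)(s,W)\;(1,s)\,ds=0 .$$
The scalar factor in the second integral is positive. So that integral is a multiple of $(1,\bar s)$, for some $\bar s$ between $\sigma$ and $S$. Taking the scalar product with $(-\bar s,1)$ gives
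$$\int_b^W(y^m-\tau)\,\big(\partial_wF_2-\bar s\,\partial_wF_1\big)(\sigma,y)\,dy=0 .$$
The weight in this integral is $1+o(1)$, and (2.7) follows.

**3.** Parametrize the first Hugoniot curve through $(\sigma^-,b)$ by $\sigma^+$. This defines $H$ and the speed $\Sigma$. The Rankine–Hugoniot relation reads
$$\int_{\sigma^-}^{\sigma^+}(\psi-\Sigma\rho)(s,b)\;(1,s)\,ds+\int_b^H\big(1-\Sigma(1+y^m)\big)\,\partial_wF(\sigma^+,y)\,dy=0 .$$
In the first integral, $|\psi|\le Ca^{11}$ by (2.4). In the second, the integrand is close to $(0,1)$.

Put $\Delta=|\sigma^+-\sigma^-|$. The second and first components give, respectively,
$$|H-b|\le Ca\,\big(a^{11}+|\Sigma|\big)\Delta,\qquad|\Sigma|\,\Delta\le Ca^{11}\Delta+C|H-b| .$$
For small $a$, these imply $|\Sigma|\le Ca^{11}$ and $|H-b|\le Ca^{13}$. ∎
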